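# Almost-Linear Reachability Preservers for $n^{2/3}$ Demand Pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A reachability preserver of an $n$-node directed graph is a subgraph that retains reachability among $p$ given demand pairs. We prove that
$$O_\varepsilon\left(n^{1+\varepsilon}+n^{1/2+\varepsilon}p^{3/4}\right)$$
edges always suffice. In particular, $n^{2/3}$ demand pairs can be preserved with $n^{1+o(1)}$ edges. The exponent $2/3$ matches the lower bound of Abboud and Bodwin [SODA '18], and the best exponent previously known was $1/2$. The bound holds even in the online model, where it is achieved by the greedy algorithm of Bodwin and Le.

## 1 Introduction

This paper concerns the following graph sparsifier.

**Definition 1** (Reachability Preservers). Let $G$ be a directed graph with a set of demand pairs. A subgraph $H$ is a *reachability preserver* if it has an $s\leadsto t$ path for each demand pair $(s,t)$ that has one in $G$.

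A single demand pair can require $n-1$ edges, so it is natural to ask how many pairs can be served at roughly that cost. Abboud and Bodwin [AB18] showed that $O(n)$ edges suffice for $n^{1/2}$ pairs. Building on Coppersmith and Elkin [CE06], they also proved a lower bound of $\Omega(n^{2/3}p^{1/2})$ edges, which is superlinear beyond $n^{2/3}$ pairs.

The upper bounds were improved by Bodwin, Hoppenworth, and Trabelsi [BHT23] and by Bodwin and Le [BL25]. The latter paper also treats the **online** model, in which each pair must be served irrevocably before the next is revealed. All of these bounds are polynomially superlinear once $p\ge n^{1/2+\Omega(1)}$. We close the gap between the two exponents.

**Theorem 2** (Main Result). *There is a deterministic polynomial-time online algorithm that, for any $n$-node directed graph and any $p$ demand pairs, builds a reachability preserver $H$ with*
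$$|E(H)|\le O_\varepsilon\left(n^{1+\varepsilon}+n^{1/2+\varepsilon}p^{3/4}\right)\quad\text{for every }\varepsilon>0.$$

**Corollary 3.** *Both offline and online, size $n^{1+o(1)}$ can be guaranteed for $p=n^c$ demand pairs if and only if $c\le 2/3$.*

| Bound (omitting the near-linear term) | Model | Almost linear up to | Citation |
|---|---|---|---|
| $O(\min\{np^{1/2},n^{1/2}p\})$ | online | $p=n^{1/2}$ | [CE06] |
| $O(n^{2/3}p^{2/3})$ | offline | $p=n^{1/2}$ | [AB18] |
| $O(n^{3/4}p^{1/2}+n^{5/8}p^{11/16})$ | offline | $p=n^{1/2}$ | [BHT23] |
| $O(n^{3/4}p^{1/2}+n^{2-\sqrt2+o(1)}p^{1/\sqrt2})$ | offline | $p=n^{1/2}$ | [BL25] |
| $O(n^{0.72}p^{0.56}+n^{0.6}p^{0.7})$ | online | $p=n^{1/2}$ | [BL25] |
| $n^{1/2+o(1)}p^{3/4}$ | online | $p=n^{2/3}$ | **this paper** |
| $\Omega(n^{2/3}p^{1/2})$ | both | $p=n^{2/3}$ | [AB18] |

Theorem 2 polynomially improves the earlier upper bounds in this table for every $p=n^c$ with $1/2<c<2$. It does not give size exactly $O(n)$, its dependence on $\varepsilon$ is not explicit, and a gap to the lower bounds remains above $p=n^{2/3}$.

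### 1.1 Other Models

Bodwin and Le show that a deterministic online bound $f(n,p)$ yields a *non-adaptive* bound $2f(n,p)$, in which the path for each pair is fixed in advance from $G$ and $p$ alone [BL25]. So Theorem 2 and Corollary 3 hold in that model too. The offline extremal size is $\Theta(\beta(n,p,\infty))$, where $\beta$ is the bridge girth function [BHT23], so our bound also applies to $\beta(n,p,\infty)$ for $p\le n^2$.

### 1.2 Organization

- Section 2 reduces Theorem 2 to a bound on path systems.
- Section 3 outlines the proof.
- Section 4 proves an entropy inequality for three families of chains.
- Section 5 uses this inequality to bound path systems.

## 2 Technical Preliminaries

### 2.1 The DAG Reduction and Path Growth

We may assume that $G$ is a DAG. Indeed, we can add an in-tree and an out-tree in each strongly connected component, using fewer than $2n$ edges, and then contract the components. Write $x\le y$ if $x$ reaches $y$.

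We use the `forwards-growth` algorithm of [BL25]. Given a reachable pair $(s,t)$, it walks from $s$ to $t$. At a node $x$, it follows an edge $(x,v)$ of $H$ with $v\le t$ if there is one. Otherwise it adds such an edge of $G$ to $H$ and follows it.

### 2.2 Path System Definitions

The following is a form of the half-bridge-freeness of [BL25].

**Definition 4.** A *half-bridge-free system* $\Pi$ is a finite poset of nodes with a sequence of chains, called *paths*, that satisfies this condition: if $\pi'$ precedes $\pi$, $x\in\pi\cap\pi'$, and $x<x^+\in\pi'$, then no $y\in\pi$ has $x^+\le y$. Its *size* is $\|\Pi\|=\sum_\pi|\pi|$.

In particular, two paths share at most one node.

For each demand pair, take the tails of the edges that it added to $H$ as a path. This gives a system of size $|E(H)|$. It is half-bridge-free: $\pi'$ added an edge $(x,v)$ with $v\le x^+$, so if $x^+\le y\in\pi$, the later demand would not have added an edge at $x$.

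Theorem 2 is trivial for $p>n^2$, so it follows from the next theorem.

**Theorem 5.** *A half-bridge-free system with $n$ nodes and $p$ paths has size $O_\varepsilon\big((np)^\varepsilon(n+p+n^{1/2}p^{3/4})\big)$.*

### 2.3 Slicings and Entropy

A *slicing* of a poset is its partition into the level sets of a monotone (order-preserving) function to a totally ordered set. Its classes are order-convex, so each meets a chain in an interval. Slicing each class of a slicing gives a slicing, by lexicographic order.

When a random point is understood, we identify a slicing with the class containing that point. We write $\mathrm H$ for Shannon entropy, and logarithms are binary.

## 3 Proof Overview

Theorem 5 says that paths of length $\ell$ and polynomially large degree $d$ require about $\ell^3d$ nodes. These are the exponents of the Guth–Katz bound for points and lines in $\mathbb R^3$ [GK15]. Our task is to find three dimensions using only a partial order.

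Three paths per node are not enough. The 2-comparable sets of Gowers and Long [GL21], with axis-parallel planes as paths, are systems of degree 3 with fewer than $\ell^{2.84}$ nodes. We use large degree as follows.

1. We partition the nodes into "cubes" at every scale, and take a system whose cubes grow at nearly the least possible rate $\alpha$.
2. Half-bridge-freeness and extremality give monotone functions that are nearly constant along certain paths. If $\alpha<3$, we can repeat this to obtain a deep binary tree of such functions. Each internal vertex comes with two families of paths, one for each subtree.
3. Along a further path, which we call a column, we average the *logarithms* of the increments of the functions in each subtree. These averages form a martingale on the tree, so at some vertex the two subtrees behave almost identically.
4. This prevents columns from crossing, and the three families then satisfy a Loomis–Whitney inequality. That contradicts $\alpha<3$.

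Several ideas are borrowed. Extracting multiscale structure from extremal examples comes from work on the Kakeya problem [KLT00, WZ22]. The summation over scales follows [Gut15, HS12]. Random pivots in a partial order are used as in [Coh97, JLS19]. Sparse cuts were recently used for undirected distance preservers in [GP26].

## 4 A Three-Direction Inequality

In this section, points are triples $z=(z_1,z_2,z_3)$, where $z_1,z_2$ are integer vectors and $z_3$ is an integer. They are ordered coordinatewise, and $z\le_i z'$ means $z_i\le z_i'$. Fix a small $\gamma>0$ and put $\theta=1-\gamma$.

**Definition 6** (Frames). A *frame* is a finitely supported random tuple $(Z,L_1,L_2,\sigma)$, where $Z$ is a point, with these properties.

- **(F1)** $\sigma$ specifies a *column* $c_0,\dots,c_{2^T}$, along which $z_3$ is constant and every coordinate of $z_1,z_2$ strictly increases. Also $Z=c_J$ for some $J<2^T$.
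- **(F2)** For $i=1,2$, the values of $Z$ that occur with a given value of $L_i$ form a chain. On it, $z_i$ is constant and $z_3$ strictly increases.
- **(F3)** $Z$ is a function of $(z_1,L_2)$, or a function of $(z_2,L_1)$.

**Theorem 7.** *For all $\gamma,K$ there is $M$ such that the following holds for large $T$. Let a random variable $\sigma$ specify $2^T+1$ integer vectors, whose coordinates are indexed by the leaves of the complete binary tree of depth $M$. Suppose each coordinate strictly increases along the sequence, by at most $2^{KT}$ in total. Let $J\in\{0,\dots,2^T-1\}$ be uniform and independent of $\sigma$.*

*Then some internal vertex has this property. In every frame where $z_1,z_2$ are the coordinates of the $J$th vector below its two children, and for every random variable $W$,*
$$\mathrm H(Z|W)\ge\theta\big(\mathrm H(Z|L_1,W)+\mathrm H(Z|L_2,W)+\mathrm H(Z|\sigma,W)\big)-O(\gamma T).$$
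*The implied constant is absolute.*

### 4.1 Sandwiching a Class by a Chain

**Lemma 8.** *For all $\theta'<1$ and $\kappa$ there is $B$ with the following property. Let $\nu$ be a finitely supported law of $(Z,\ell_1,\ell_2,\ell_3)$, where the values of $Z$ given $\ell_i$ form a chain with $z_i$ constant. Let $Q$ be a slicing. Suppose that for every event $\mathcal E$ and every slicing $P$ refining $Q$, the entropies under $\nu|\mathcal E$ satisfy*
$$\mathrm H(P|Q)-\theta'\sum_i\mathrm H(P|Q,\ell_i)\le\kappa\log(2/\nu(\mathcal E)).\tag{1}$$
*Let $\ell_i^-,\ell_i^+$ be the first and last points of the chain of $\ell_i$ in the class $Q(Z)$. Then some slicing $P$ cuts each class of $Q$ into at most $B$ classes and satisfies, with probability at least $1/2$,*
$$\ell_i^-\le_j z\le_j\ell_i^+\qquad\text{for all }i\ne j\text{ and all }z\in P(Z).$$

*Proof.* Fix $i\ne j$. Write $\ell=\ell_i$, and let $\ell'$ be the chain other than $\ell_i,\ell_j$. We claim that for a large constant $m$, the event
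$$\mathcal B:\quad \nu\big(\{z:\ell^-\le_j z\le_j Z\}\,\big|\,Q(Z)\big)<m^{-4}$$
has probability below $1/100$.

The claim and its mirror image for $\ell^+$ imply the lemma. Draw $10m^4$ test points from each class of $Q$, and let $P$ record all $\le_j$-comparisons with them, for $j=1,2,3$. For some draw, with probability at least $1/2$, all twelve sets in question contain a test point. These test points give the required inequalities on all of $P(Z)$.

Suppose then that $\nu(\mathcal B)\ge1/100$. All slicings below refine the classes of $Q$ by functions of $z_j$, so the term for $\ell_j$ in (1) vanishes. Choose constants $1\ll\Lambda\ll m$.

*Step 1: random cuts.* Put $U=\{z:\ell^-\le_j z\}$. In each class of $Q$, cut by $m$ independent samples of $U$, obtaining $P_0$. A chain meets at most $m+1$ of the pieces, so (1) gives $\mathrm H(P_0|Q)=O(\log m)$. The expected entropy added by successive cuts is nonincreasing. We can therefore fix $P_0$ so that, for one more sample of $U$ in each class,
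$$\mathbb E\sum_{C\in P_0}\min\{\nu(C\cap U),\nu(C\setminus U)\}=O\!\left(\frac{\log m}{m}\right).\tag{2}$$
This remains true for every refinement of $P_0$.

*Step 2: making cones large.* Consider an event $\mathcal E\subseteq\mathcal B$ and a slicing $P$ refining $P_0$. The *weight* of a subset $S$ of a class $q$ of $Q$ is $\nu(\mathcal E\cap\{Z\in S\})/\nu(q)$. The *upper cone* of $z$ is $\{z'\in P(z):z\le_j z'\}$, and the lower cone is defined similarly.

Choose $\mathcal E$, $P$ and $a,g,e\ge0$ to maximize $a+g/2-\Lambda e$, subject to the following.

- $\nu(\mathcal E)\ge2^{-e}$.
- On $\mathcal E$, each of $\ell,\ell'$ meets at most $2^e$ classes of $P$ in any class of $P_0$.
- Every class of $P$ has weight at most $2^{-a}$.
- On $\mathcal E$, either all upper cones or all lower cones have weight at most $2^{-a-g}$.

The choice $(\mathcal B,P_0,0,0,7)$ is feasible. At the maximum, at most a quarter of $\mathcal E$ has a lower cone of weight below $2^{-a-g-6\Lambda}$. Otherwise, passing to that part would add $6\Lambda$ to $g$ and only $2$ to $e$. The same holds for upper cones.

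Say that the last constraint holds for upper cones. From each class of $P$, draw $k=\lceil2^{g+6\Lambda}\rceil$ points according to $\nu|\mathcal E$, and classify $z$ by the first drawn point that is $\le_j z$. This is a slicing. Each class of points assigned to a drawn point lies in an upper cone.

A point whose lower cone has weight at least $2^{-a-g-6\Lambda}$ is assigned with probability above $0.6$. Lower cones along a chain are nested, so the $r$th drawn point is used on that chain with probability at most $1/r$. Hence, for some draw, on a quarter of $\mathcal E$ the point is assigned and both chains meet $O(\log k)$ new classes in its old class.

Thus $(a+g,\,0,\,e+O(\log(g+\Lambda)))$ is feasible, and maximality gives $g=O_\Lambda(1)$.

Jensen's inequality gives $\mathrm H(P|Q)\ge a-e$ under $\nu|\mathcal E$. So (1) yields $a\le2\log(m+1)+(\kappa+3)e+\kappa$. Since $a+g/2-\Lambda e\ge-7\Lambda$, we obtain
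$$e\le 3\log m/\Lambda,\qquad a\le3\log m.$$

*Step 3: counting classes.* On half of $\mathcal E$, both cones of $Z$ have weight $\Omega_\Lambda(2^{-a})$. The set $U$ contains the upper cone, and it meets the lower cone in weight less than $m^{-4}$. Thus $U$ splits $P(Z)$ into two parts of weight $\Omega_\Lambda(2^{-a})$.

By (2) and Markov's inequality, on a quarter of $\mathcal E$ this happens and $U$ splits at most $2^{a'}$ classes of $Q(Z)$ in this way, where
$$0\le a'=a+e-\log m+O_\Lambda(\log\log m).$$
On this event $\mathrm H(P|Q,\ell)\le a'$, so (1) gives
$$a-e-2-\theta'\big(a'+\log(m+1)+e\big)\le\kappa(e+3).$$
Therefore $(1-\theta')a\le(\kappa+3)e+O_\Lambda(\log\log m)$. But $a'\ge0$ implies $a\ge\frac12\log m$. For large $\Lambda$ and $m$, this is a contradiction. ∎

### 4.2 One Block of Scales

Fix a frame, a large integer $D$, and $R=\lceil1/\gamma\rceil$. Let $\sigma_k$ consist of $\sigma$ and the first $kD$ bits of $J$. It specifies a *stretch* of the column, and consecutive stretches share an endpoint. The *net* of $\sigma_{k-1}$ consists of the endpoints of the stretches $\sigma_{k+R}$ inside it.

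A *crossing in block $k$* consists of net points $u<u'<v$ of one possible value of $\sigma_{k-1}$, and net points $\tilde u<\tilde v$ of a second, such that
$$\tilde u\le_1u,\qquad v\le_1\tilde v,\qquad u'\le_2\tilde u,\qquad\tilde v\le_2v,\tag{3}$$
or such that (3) holds with 1 and 2 exchanged.

For a law $\mu$ on the support of the frame, define
$$\mathcal F_k(\mu)=\mathrm H(Z)-\theta\big(\mathrm H(Z|L_1)+\mathrm H(Z|L_2)+\mathrm H(Z|\sigma_k)\big),\qquad f_k=\min_\mu\mathcal F_k(\mu).$$
Note that $\mathcal F_k-D\le\mathcal F_{k-1}\le\mathcal F_k$.

**Lemma 9.** *If $D$ is large in terms of $\gamma$ and block $k$ has no crossing, then*
$$f_{k-1}\ge\min\{f_k-2\gamma D,\ f_{k+R}-2D\}.$$

*Proof.* Implied constants may depend on $\gamma$. Put $\theta'=1-\gamma/2$ and $(\ell_1,\ell_2,\ell_3)=(L_1,L_2,\sigma_k)$. For a slicing $Q$, let
$$S(\mu,Q)=\mathrm H(Q)-\theta'\sum_i\mathrm H(Q|\ell_i).$$
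Choose $(\mu,Q)$ to minimize $\mathcal F_{k-1}(\mu)-\gamma S(\mu,Q)$. The minimum is at most $f_{k-1}$.

Revealing whether an event of probability $\rho$ occurs changes each entropy by at most $O(\rho\log(2/\rho))$. Neither conditional law beats the minimum. So if $\nu$ is $\mu$ conditioned on the event, then $(\nu,Q)$ is within $O(\log(2/\rho))$ of the minimum. Comparing $Q$ with its refinements proves (1). For $\rho\ge1/8$, comparing it also with the trivial slicing gives
$$\mathcal F_{k-1}(\nu)-\gamma S(\nu,Q)\le f_{k-1}+O(1),\qquad S(\nu,Q)\ge-O(1).\tag{4}$$
Let $\mathcal F_k(\nu|Q)\ge f_k$ be the average of $\mathcal F_k$ over the classes of $Q$. The chain rule gives
$$\mathcal F_{k-1}(\nu)\ge\mathcal F_k(\nu|Q)-D+\tfrac{\theta}{\theta'}S(\nu,Q)+\big(1-\tfrac\theta{\theta'}\big)\mathrm H(Q).\tag{5}$$
By (4) and (5), $\mathrm H(Q)=O(D)$ under $\nu$.

Apply Lemma 8 to $(\mu,Q)$, obtaining $P$ and an event of probability at least $1/2$. For each value of $(\sigma_k,P)$, list the stretches $\sigma_{k+R}$ that occur on this event. Call an outcome *marginal* if its stretch is the first or one of the last two.

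*Case 1: marginal outcomes have probability at least $1/4$.* Condition on them. Then $\mathrm H(\sigma_{k+R}|\sigma_k,Q)=O(1)$, so $\mathcal F_k(\nu|Q)\ge f_{k+R}-O(1)$. Now (4) and (5) give $f_{k-1}\ge f_{k+R}-D-O(1)$.

*Case 2: the other outcomes of the event have probability at least $1/4$.* Condition on them and apply Lemma 8 with $P$ in place of $Q$. Hypothesis (1) persists because $P$ is a bounded refinement of $Q$. We obtain a slicing $P'$ and an event of total probability at least $1/8$. Let $\nu$ be the conditional law. Every outcome of $\nu$ satisfies:

- **(a)** $L_i^-\le_jz\le_jL_i^+$ for all $z\in P(Z)$, $i\in\{1,2\}$ and $j\ne i$. Here $L_i^\pm$ lie on $L_i$ in $Q(Z)$.
- **(b)** The stretch $\sigma_k$ has interior net points $c^-<c^+<c^{++}$ in $P(Z)$, with $c^-\le_jz\le_jc^+$ for all $z\in P'(Z)$ and $j\in\{1,2\}$.

For (b), take the left endpoints of the second stretch and of the last two stretches in the list. They lie in $P(Z)$ by convexity. Note that (b) makes $\sigma_k$ a function of $(P',\sigma_{k-1})$.

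It suffices to prove
$$\mathcal F_{k-1}(\nu)\ge f_k-O(\log D).\tag{6}$$
Indeed, $S\le\mathrm H(Q)$ and (5) give $S(\nu,Q)\le\mathcal F_{k-1}(\nu)+D-f_k$. Then (4) and (6) give $f_{k-1}\ge f_k-\gamma D-O(\log D)$.

*Splitting $\nu$.* The *span* of a class of $P'$ is the smallest interval containing the values of $z_3$ that occur in it. Label the class by $\lfloor-\log\nu(z_3\in\text{span})\rfloor$. This label has mean at most $\mathrm H(P')=O(D)$, so it has entropy $O(\log D)$.

Given the label and $\sigma_{k-1}$, lay out the outcomes on $[0,1]$ in the order of $\sigma_k$. Let the stretch containing $1/2$ occupy $[a,1-b]$, and put $y=\max\{a,\frac12-b\}$. Pair $[0,a]$ with $[\frac12,\frac12+a]$, and pair $[y,\frac12]$ with $[y+\frac12,1]$. The remainder lies in one stretch.

This writes $\nu$ as a mixture, with mixing entropy $O(\log D)$, of two kinds of laws. In the first kind, $\sigma_k$ is a function of $\sigma_{k-1}$, so $\mathcal F_{k-1}\ge f_k$. The second kind comes in pairs $\nu^-,\nu^+$ of equal weight. They have the same label and the same law of $\sigma_{k-1}$, and in each $\sigma_{k-1}$ the stretches of $\nu^-$ precede those of $\nu^+$. For (6), it remains to show that
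$$\mathcal F_{k-1}(\nu^-)+\mathcal F_{k-1}(\nu^+)\ge2f_k-O(1).\tag{7}$$

*Counting links.* Sample $\sigma_{k-1}$. Given it, sample classes $C^-,C^+$ of $P'$ independently from $\nu^-,\nu^+$. Then sample $L_1$ from $\nu^-$ given $C^-$, and $L_2$ from $\nu^+$ given $C^+$. We claim that $(L_1,L_2)$ leaves only $O(1)$ possibilities for $(C^-,C^+)$.

Suppose two possibilities $(C^-,C^+)$ and $(\tilde C^-,\tilde C^+)$ have different $Q$-classes at both ends. Say that $C^-$ comes first on $L_1$. By (a) and (F2), its column has the smaller $z_3$, so $C^+$ comes first on $L_2$.

Take $u=c^+$ and $u'=c^{++}$ at $C^-$, and take $v=c^+$ at $C^+$. Take $\tilde u=c^-$ at $\tilde C^-$ and $\tilde v=c^-$ at $\tilde C^+$. Since $z_i$ is constant on $L_i$, (b) gives $\tilde u\le_1u$ and $\tilde v\le_2v$. Also (a) gives $u'\le_2\tilde u$ and $v\le_1\tilde v$. This is a crossing, a contradiction.

Hence all possibilities share their $Q$-class at one end, say the upper end. This leaves $O(1)$ choices of $C^+$. Fix one. The possible lower $Q$-classes give disjoint intervals $[z_3(L_1^-),z_3(L_1^+)]$. Each meets the span of $C^+$. Each also has at least half the probability of that span, by (a) and the equality of labels. So there are at most four, which proves the claim.

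By the claim and conditional independence,
$$\mathrm H(C^-,C^+)\le\mathrm H(C^-)-\mathrm H(C^-|L_1)+\mathrm H(C^+)-\mathrm H(C^+|L_2)+O(1).$$
The same holds with $L_1,L_2$ exchanged. The left side is at least $\mathrm H(C^\mp)+\mathrm H(C^\pm|\sigma_{k-1})$ for either choice of sign. Adding the two inequalities shows that
$$\mathrm H(P')-\mathrm H(P'|L_1)-\mathrm H(P'|L_2)-\mathrm H(P'|\sigma_{k-1}),$$
summed over $\nu^-$ and $\nu^+$, is at least $-O(1)$. Inside each class of $P'$ we have $\mathcal F_{k-1}=\mathcal F_k\ge f_k$. The chain rule now gives (7). ∎

### 4.3 Averaging over the Tree

*Proof of Theorem 7.* Fix $D\ge1/\gamma$ as in Lemma 9. We ignore rounding in the number of blocks, which costs $O(1)$.

For points $u<v$ of the column and a tree vertex $x$, let $G_x(u,v)$ be the average of $\log(v_b-u_b)$ over the leaves $b$ below $x$. Write $G_x(\sigma_k)$ when $u,v$ are the endpoints of $\sigma_k$. For net points $u<v$ of $\sigma_{k-1}$, put
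$$\xi_x(u,v)=G_x(\sigma_{k-1})-G_x(u,v)\ge0.$$
As $k$ grows, $G_x(\sigma_k)$ decreases by at most $KT$ in total. Also $\sigma_{k+R}$ is uniform among the $2^{(R+1)D}$ stretches of $\sigma_{k-1}$. So for a random block, the expectation of $\max_{u,v}\xi_x(u,v)$ is bounded in terms of $K,R,D$.

Choose a random internal vertex, by choosing a uniform level and then a uniform vertex at that level. Call its children $1$ and $2$. Along a random root-to-leaf path, $\xi_x(u,v)$ is a nonnegative martingale. Telescoping the expectation of $2^{-\xi_x}\in[0,1]$ gives
$$\mathbb E\big(2^{-\xi_1/2}-2^{-\xi_2/2}\big)^2\le2/M.$$
Together with the bound on expectations, this shows that $\max_{u,v}|\xi_1-\xi_2|\to0$ in probability as $M\to\infty$, uniformly in $T$ and in the law of $\sigma$.

Choose a constant $\xi_0$, independent of $M$, such that all $\xi_1,\xi_2$ in a random block are at most $\xi_0$ with probability at least $1-\gamma$. Put $\eta=2^{-\xi_0}/3$. In such a block, Jensen's inequality and $\log(1+y)\ge y$ on $[0,1]$ give
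$$G_i(u,v)-G_i(u',v)\ge2^{-\xi_i(u,u')}\ge3\eta\qquad(u<u'<v).\tag{8}$$

Put $\Gamma=G_1-G_2$, and divide the blocks into groups of $B_0$ consecutive blocks. At the start of each group, record the value of $\Gamma$ on the current stretch, rounded to the nearest multiple of $\eta$. Call a block *good* if (8) holds and $\Gamma(u,v)$ is within $\eta$ of the recorded value for all its net pairs. Record also which blocks are good.

The total variation of $\Gamma(\sigma_k)$ is at most $2KT$. Encoding successive differences, the whole record has entropy at most
$$\frac TD+O\!\left(\frac{T}{B_0D}\log\frac{KB_0D}{\eta}\right)+o(T),$$
which is $O(\gamma T)$ for large $B_0$.

We have $\Gamma(u,v)=\Gamma(\sigma_{k-1})-\xi_1+\xi_2$, and $\Gamma(\sigma_k)$ is one of these values. So for large $M$, the expected fraction of bad blocks is at most $2\gamma$. Fix a vertex for which this holds.

After conditioning on the record, a good block has no crossing. Indeed, (3) and (8) would give $\Gamma(\tilde u,\tilde v)\ge\Gamma(u,v)+3\eta$, and the exchanged case is symmetric.

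At the last block, $f_{T/D}\ge0$. For example, in the first case of (F3),
$$\mathrm H(Z)=\mathrm H(z_1)+\mathrm H(Z|z_1)\ge\mathrm H(Z|L_2)+\mathrm H(Z|L_1).$$
Use Lemma 9 at good blocks, and $f_{k-1}\ge f_k-D$ at bad blocks and at the last $R$ blocks. This gives $\mathbb Ef_0\ge-O(\gamma T)$, where the expectation is over the record. Since $f_0$ is a minimum over all laws on the support, the bound survives conditioning on $W$. Removing the conditioning on the record costs $O(\gamma T)$. ∎

## 5 Bounding Half-Bridge-Free Systems

### 5.1 Setup and Initial Bound

We work with sequences of examples and keep only exponents. Everything depends on a parameter $N\to\infty$, and every random variable takes $N^{O(1)}$ values.

To *restrict* is to pass to a subsequence and replace the law by one of density at most $N^{o(1)}$ with respect to it. A variable $Y$ has *exponent* $h(Y)$ if it takes at most $N^{h(Y)+o(1)}$ values, each with probability at most $N^{-h(Y)+o(1)}$. We use four routine facts.

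- **Regularization.** By dyadic pigeonholing, a restriction gives any variable an exponent, and later restrictions preserve it. Likewise a numerical quantity in $[1,N^{O(1)}]$ can be made $N^{c+o(1)}$. Diagonalization handles countably many variables. We do this without comment for all tuples that appear.
- **Entropy.** We have $\mathrm H(Y)=(h(Y)+o(1))\log N$. So the conditional exponents $h(\cdot|\cdot)$ and the corresponding mutual informations $I(\cdot\,;\cdot|\cdot)$ obey the Shannon inequalities. We say that $W$ *determines* $Y$ if $h(Y|W)=0$. A restriction then makes $Y$ an exact function of $W$.
- **Attainment.** A bounded supremum of exponents over restrictions is attained: for each $k$, take a sufficiently large index from a restriction within $1/k$ of the supremum. It stays attained under later restrictions.
- **Interval rule.** If two variables cut a path into intervals, then given the path, one determines the other. This holds because the common refinement has at most as many intervals as the two partitions together.

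**Definition 10.** An *ensemble* is a sequence of half-bridge-free systems on $N^{O(1)}$ nodes, with a random incidence $X\in L$ between a node and a path. Each path has nested partitions into intervals, at levels $0,\dots,\lfloor\tau\log N\rfloor$, where $\tau>0$. The *segment* $L_t$ is the interval containing $X$ at level $\lfloor t\log N\rfloor$, and it records which path it belongs to. We require
$$L_0=L,\qquad h(L_t|L)=t,\qquad h(X|L_\tau)>0,\qquad h(L|X)>0.$$
Let $\mathcal V(t)$ be the supremum of $h(Q)$ over restrictions and over slicings $Q$ determined by $L_t$. Let $\alpha$ be the infimum of $\mathcal V(\tau)/\tau$ over all ensembles.

**Theorem 11.** $\alpha\ge3$.

*Proof of Theorem 5 from Theorem 11.* Suppose a sequence of systems has $\|\Pi\|\ge N^\varepsilon(n+p+n^{1/2}p^{3/4})$, where $N=np$. Take a uniform incidence. Then $\ell=h(X|L)$ and $d=h(L|X)$ are positive.

Restrict so that $X$ is uniform on the same number of nodes of each path, a power of two, and use dyadic segments. For any $\tau<\ell$, Theorem 11 gives a slicing of exponent at least $3\tau$ that cuts no segment $L_\tau$.

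A typical node lies on $N^{d-o(1)}$ segments that contain a second node. These second nodes are distinct and lie in its class. So $n\ge N^{3\tau+d-o(1)}$. Letting $\tau\to\ell$ gives $n\ge N^{-o(1)}(\|\Pi\|/p)^3(\|\Pi\|/n)$, a contradiction. ∎

From now on, scales are rational unless stated otherwise, and we restrict each ensemble so that every $\mathcal V(t)$ is attained. Monotone functions of the scale are extended to real arguments when we differentiate them.

**Lemma 12** (Initial Bound). *We have $\alpha\ge1$, and $\mathcal V(t)-\alpha t$ is nondecreasing.*

*Proof.* Rank the nodes by a linear extension. Restrict so that the ranks on each segment $L_t$ span a range $N^{c+o(1)}$. The slicing $\lfloor\text{rank}/N^c\rfloor$ is determined by $L_t$, and together with $L$ it determines $L_t$. Thus $\mathcal V(t)\ge t$.

Let $s<t$, and let $Q$ attain $\mathcal V(s)$ as an exact function of $L_s$. By Markov's inequality, after discarding classes of total probability $o(1)$, conditioning on any sequence of classes gives an ensemble with paths $L_s$ and $\tau=t-s$.

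Fix $\eta>0$. For large $N$, each class carries a law of density at most $N^\eta$, and a slicing that is a function of $L_t$ and whose classes have probability at most $N^{-\alpha(t-s)+\eta}$. Otherwise the failing classes would contradict the definition of $\alpha$. Combine these slicings and let $\eta\to0$ slowly. This gives $\mathcal V(t)\ge\mathcal V(s)+\alpha(t-s)$. ∎

### 5.2 Cubes

Fix an ensemble in which each $\mathcal V(t)$ is attained by an exact function of $L_t$. Call its law $\mu_0$, and discard from each path the incidences outside the support.

We build nested slicings $Q_t$, one level at a time. Their classes are the *cubes*. An incidence is *uncut* up to a level if, at that level and all earlier ones, its segment lies in one cube. At each level, choose a refinement $Q$ of the previous slicing that maximizes
$$\mathrm H(Q)-\log^2N\cdot\Pr[\text{cut at this or an earlier level}].$$
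Telescoping shows that the total probability of being cut is $O(1/\log N)$. We restrict $(X,L)$ to incidences that are never cut.

By maximality, $Q_t$ refines every slicing that cuts no segment $L_t$. Hence $h(Q_t)=\mathcal V(t)$. Maximality also gives, for every cube $q$ at scale $t$ and every up-set $U$,
$$\mu_0(\text{uncut up to }t,\ U\text{ splits }L_t\mid q)\ge\frac{\min\{\mu_0(U|q),1-\mu_0(U|q)\}}{\log^2N}.\tag{9}$$
Since $\mathcal V$ strictly increases, $L_s$ does not determine $Q_t$ for $s<t$. By the interval rule, $(L,Q_t)$ determines $L_s$ for all $s<t$. It therefore determines $L_t$, even for real $t$.

A *companion at scale $t$* is a further random incidence $(X',\sigma)$ with $Q_t(X')=Q_t(X)$, uncut up to $t$, whose law is a restriction of $\mu_0$. The incidence $(X,L)$ is itself a companion.

A companion is *fresh* if it is drawn from $\mu_0(\cdot|Q_t)$, conditioned on an event of probability $N^{-o(1)}$ that may depend on earlier variables. It then has zero mutual information with any earlier variable $Y$, given $Q_t$. Consequently, for $s<t$,
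$$h(\sigma_t|\sigma_s,Y)\ge t-s-I(Q_t;Y|Q_s).\tag{10}$$

**Lemma 13** (Large Cones). *For any companion, after a restriction, both $\{x\ge X'\}$ and $\{x\le X'\}$ have measure $N^{-o(1)}$ under $\mu_0(\cdot|Q_t)$.*

*Proof.* Otherwise we may assume, say, that all upper cones have measure at most $N^{-c}$ for some $c>0$. In each cube, order the possible values of $X'$ randomly, and classify each node by the first of them below it. As in Lemma 8, a segment meets $O(\log N)$ classes in expectation. Each class has probability at most $N^{-\mathcal V(t)-c+o(1)}$. This contradicts the definition of $\mathcal V(t)$. ∎

Now let $Y$ specify a monotone integer-valued function $\phi$ on the nodes, with $|\phi|\le N^{O(1)}$. Let $r(t)$ be the supremum of those $c$ for which $|\phi(X')-\phi(X'')|=N^{c+o(1)}$, over restrictions and pairs of companions at scale $t$. It is $-\infty$ if there is no such $c$. We restrict so that it is attained. The function $r$ is nonincreasing. When $r(t)\ge0$, put
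$$\phi_t=\lfloor\phi(X)/N^{r(t)}\rfloor.$$
Evaluating this at another companion changes it by at most $N^{o(1)}$, so it changes no exponents.

**Lemma 14.** *$(Q_t,Y)$ determines $\lfloor\phi(X)/N^c\rfloor$ for every $c\ge r(t)$. If $r(t)\ge0$, there is a fresh companion $\sigma$ such that $(\sigma,Y,\phi_t)$ determines $\sigma_t$. We say that $\sigma$ **reads** $\phi$. For $s<t$,*
$$h(\phi_t|Q_s,Y)\ge h(\phi_t|\sigma_s,Y)\ge t-s-I(Q_t;Y|Q_s).\tag{11}$$

*Proof.* The first statement holds because a conditionally independent copy of $(X,L)$, given $(Q_t,Y)$, is a companion.

Take two companions attaining $r(t)$. By Lemma 13, each of the $N^{r(t)+o(1)}$ thresholds between their $\phi$-values has measure $N^{-o(1)}$ on both sides in the cube. By (9), with probability $N^{-o(1)}$, a sample from $\mu_0(\cdot|Q_t)$ is uncut and its segment is split by $N^{r(t)-o(1)}$ of these thresholds. Draw $\sigma$ conditioned on this.

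A threshold splits at most one segment of a path. So $(\sigma,Y,\phi_t)$ leaves $N^{o(1)}$ choices of $\sigma_t$. Now (11) follows from (10). ∎

We will twice use the following instance of the chain rule. Suppose that, given $Y$, the cube $Q_t$ and the segment $L_s$ each determine both $\psi_t$ and $\phi_t$, and that $W$ determines $Q_s$ and $\psi_t$. Then
$$\mathcal V(t)-\mathcal V(s)\ge h(\psi_t|Q_s,Y)+h(\phi_t|W,Y)+h(L_t|L_s,Y).\tag{12}$$

The next lemma is the only step in the proof of Theorem 11 that uses half-bridge-freeness.

**Lemma 15.** *Let $s<t$. Restrict so that Lemma 13 holds for $X$ at scale $t$. Draw a second node independently from $L_s$, and let $A$ be its cube at scale $t$. Then $I(A;Q_t|Q_s)\ge t-s$.*

*Proof.* Set aside the last incidence of each segment $L_t$, and then the incidence of the earliest remaining path at each node. These have total probability $o(1)$, since $h(X|L_t)>0$ and $h(L|X)>0$. For every other incidence $(x,L)$, an earlier path leads from $x$ to a node $x^+>x$ of the same cube, and $x^+$ has large cones.

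With probability $1-o(1)$, the two sampled nodes are distinct, say $x<y$, and such an $x^+$ exists. Every node below $x$ is below every node above $y$. By Definition 4, no node above $x^+$ is below a node below $y$. So the relation $\le$ and its complement both have density $N^{-o(1)}$ on $Q_t(x)\times Q_t(y)$.

The variance of a function of two independent variables is at most the sum of its two expected conditional variances. Hence, with probability $N^{-o(1)}$, a random node $v$ of one of the cubes has a cone that splits the other into two parts of measure $N^{-o(1)}$. By symmetry, suppose that $v$ is drawn from $A$, and condition on this event.

By (9), there is a fresh companion whose segment $\sigma_t$ is split by this cone. Then $(\sigma_s,v)$ determines $\sigma_t$. By (10), $t-s\le I(Q_t;v|Q_s)\le I(Q_t;A|Q_s)$. ∎

### 5.3 Bootstrapping

Assume for contradiction that $\alpha\le3-\beta$, for a rational $\beta\in(0,1]$. Put $K=100/\beta$. Implied constants may depend on $\beta$, and $\epsilon>0$ is small.

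Let $A$ be as in Lemma 15, with $h(A|Q_s)<h(L|X)$. Take one disjoint copy of the poset for each value of $A$, with the incidence $(A,X)\in(A,L_s)$. This is again an ensemble, and we keep the original numbering of its scales. Its cubes $A_t$ refine $(A,Q_t)$. The next lemma says that they are smaller than the original cubes, but only slightly, throughout a long range of scales.

**Lemma 16.** *Suppose that $\mathcal V'(t^*)\le\alpha+\epsilon$ at a real $t^*\in(0,\tau)$. Then for arbitrarily small $w$ there are scales $t_0\in[t^*,t^*+w]$, $t_1=t_0+w$ and $t_2=t_0+2w$, and such a variable $A$ with $s=t_0$, for which*
$$h(A|Q_{t_0})=O(\epsilon w),\qquad h(A_{t_2}|Q_{t_2})=O(\epsilon w),$$
$$h(A_t|Q_t,A)\ge\epsilon w\quad\text{for }t\in[t_1,t_2].$$

*Proof.* Choose $\bar t>t^*$ close to $t^*$, then a tiny $\delta$, and then $t_0\in[t^*,t^*+\delta]$. For $t\in[t_0+\delta,\bar t]$ we have
$$e(t):=\mathcal V(t)-\mathcal V(t_0)-\alpha(t-t_0)\le4\epsilon(t-t_0).$$
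Take $A$ from Lemma 15 at the scales $t_0,t_0+\delta$, so that $h(A|Q_{t_0})\le4\delta$. Put $g(t)=h(A_t|Q_t,A)$. Lemma 15, together with Lemma 12 for the new ensemble, gives
$$g(t)\ge\delta-e(t),\qquad g(t')\ge g(t)-e(t')\qquad(t_0+\delta\le t\le t').$$

Keep only the most likely value of $A$ in each cube $Q_{t_0}$. This gives a law of density at most $N^{4\delta+o(1)}$, under which $A_{\bar t}$ is a slicing of the original poset. Its exponent is at least $h(A_{\bar t})-4\delta$. As $\delta\to0$, the limit superior of such exponents is at most $\mathcal V(\bar t)$, by diagonalization. So for small $\delta$ we have $g(\bar t)\le\epsilon(\bar t-t_0)$.

Let $w$ be the largest number of the form $2^{-i}(\bar t-t_0)$, $i\ge1$, with $g(t_0+w)>9\epsilon w$. This inequality holds whenever $\delta\le w<\delta/(13\epsilon)$, so $w$ exists and $\delta=O(\epsilon w)$. By the choice of $w$, $g(t_2)\le18\epsilon w$. On $[t_1,t_2]$ we have $g\ge9\epsilon w-8\epsilon w$. ∎

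**Definition 17.** A *tree of depth $j$ and error $\epsilon$* consists of a variable $Y$ and a set $\mathcal T$ of real scales of positive measure. The variable $Y$ specifies a monotone function for each leaf of the binary tree of depth $j$. At every $t\in\mathcal T$ we require the following.

- **(T1)** The functions $\mathcal V(u)-\alpha u$, $I(Q_u;Y)$ and $I(L_u;Y)$ have derivative at most $\epsilon$ at $u=t$.
- **(T2)** Each leaf $\phi$ has $r\ge0$ near $t$ and $r'(t)\ge-K$. Also $(L_s,Y)$ determines $\phi_{s'}$ for some $s<t<s'$.
- **(T3)** Each internal vertex is deficient at $t$.

Here *deficient* means the following. The vertex comes with a part $Y_0$ of $Y$ that specifies the leaves below it. It also comes with segments $L^1,L^2$ of two companions at a scale above $t$, and a nondecreasing real function $s(u)$ that stays below some $s_0<t$ for $u$ near $t$. Let $\Phi^i_u$ list the $\phi_u$ below child $i$, and put $Z_u=(\Phi^1_u,\Phi^2_u,Q_{s(u)})$. Conditioning everything on $Y_0$, we require:

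- **(D1)** For $u$ near $t$, $L^i$ determines $\Phi^i_u$, and $(L^i,Q_{s(u)})$ determines $Z_u$. Also $(\Phi^1_u,L^2)$ or $(\Phi^2_u,L^1)$ determines $Z_u$.
- **(D2)** At $t$, the function $h(Z_u)$ has derivative at most $K$, and
$$F(u)=h(Z_u)-h(Z_u|L^1)-h(Z_u|L^2)$$
has derivative at most $1-\beta/2$.

**Lemma 18.** *There are ensembles with trees of depth $0$ and arbitrarily small error.*

*Proof.* Take an ensemble with $\mathcal V(\tau)\le(\alpha+\epsilon/2)\tau$. By Lemma 12, some $t^*$ has $\mathcal V'(t^*)\le\alpha+\epsilon$. Apply Lemma 16. Divide $[t_1,t_2]$ into equal intervals of length $\lambda\le\epsilon w/10$. On one of them, $[s,s+\lambda]$, both $\mathcal V(u)-\alpha u$ and $I(Q_u;A)$ increase by $O(\epsilon\lambda)$.

Put $Y=(A,Q_s)$ and $g=h(A_s|Y)\ge\epsilon w$. Number the cubes $A_s$ that occur with a given $Y$ in their slicing order. This numbering extends to a monotone function $\phi$ with values at most $N^{g+o(1)}$, and $(L_s,Y)$ determines $\phi(X)$.

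On $[s,s+\lambda]$ we have $h(\phi(X)|Q_u,Y)\ge g-4\lambda>0$. So Lemma 14 gives $g-4\lambda\le r(u)\le g$, and $r'\ge-8$ on half of the interval. The function $I(L_u;Y)$ is constant there. By Markov's inequality, (T1) holds with error $\sqrt\epsilon$ outside an $O(\sqrt\epsilon)$ fraction of the interval. ∎

**Lemma 19.** *A tree of depth $j$ and sufficiently small error $\epsilon$ yields a tree of depth $j+1$ and error $\sqrt\epsilon$.*

*Proof.* Apply Lemma 16 at a density point $t^*$ of $\mathcal T$. Take $w$ small enough that:

- $\mathcal T$ fills a $1-\epsilon$ fraction of $[t_1,t_2]$;
- the functions in (T1) increase by $O(\epsilon w)$ on $[t_0,t_2+w]$;
- $(L_{t_0},Y)$ determines $\phi_{t_2+w}$ for every leaf $\phi$.

A superscript $A$ will refer to the ensemble with cubes $A_t$.

*Step 1: a second copy of the tree.* Fix one leaf $\chi$. By (11),
$$h(\chi_{t_2+w}|Q_{t_2},Y)\ge w-O(\epsilon w)>h(A_{t_2}|Q_{t_2}).$$
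So $(A_{t_2},Y)$ does not determine $\chi_{t_2+w}$, and hence $r^A(t_2)>r(t_2+w)$. It follows that $(L_{t_0},Y)$ determines $\chi^A_{t_2}$.

In the $A$-ensemble, draw a fresh companion $L'$ at scale $t_2$ that reads $\chi$. Draw it together with its own copy of all the variables of the tree, including a copy $Y'$ of $Y$. The law of this copy is a restriction of the original law, so it has the same exponents. It shares the cubes $A_u$ and $Q_u$ for $u\le t_2$. Thus its leaves and internal vertices keep their properties below $t_2$, with $L'$ in place of $L$.

Join the two trees at a new root, and put $\bar Y=(Y,Y',A,Q_{t_1})$. We have
$$I(A_{t_2};Y|Q_{t_0})\le I(Q_{t_2};Y|Q_{t_0})+h(A_{t_2}|Q_{t_2})=O(\epsilon w),$$
and likewise for $Y'$. The two copies have zero mutual information given $A_{t_2}$. Hence $I(A_{t_2};Y,Y'|Q_{t_0})=O(\epsilon w)$, and
$$I(L_{t_2};Y,Y'|L_{t_0})\le I(L_{t_2};Y|L_{t_0})+I(A_{t_2};Y'|Q_{t_0})=O(\epsilon w).$$
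The same holds for $L'$. Adding $A$ costs $O(\epsilon w)$. So each of the nondecreasing functions
$$\mathcal V(u)-\alpha u,\quad I(Q_u;\bar Y),\quad I(A_u;\bar Y),\quad I(L_u;\bar Y),\quad I(L'_u;\bar Y)\tag{13}$$
increases by $O(\epsilon w)$ on $[t_1,t_2]$.

*Step 2: all leaves vary slowly along both paths.* Fix a rational $\lambda\le\epsilon w/4$. Suppose that the functions (13) increase by at most $\beta\lambda/10$ on an interval $[s,t]\subseteq[t_1,t_2]$ of length $\lambda$. Put $s'=t-\beta\lambda/10$. We claim that $(A_{s'},\bar Y)$ determines $\phi_t$ for every leaf $\phi$ of either copy.

Suppose not. Then $r^A(s')>r(t)$, and (11) in the $A$-ensemble gives
$$h(\phi_t|A_s,\bar Y)\ge\lambda-2\beta\lambda/10.$$
Let $\psi$ be the monotone function that defines $A_s$ on the copy of the poset indexed by $A$. Since $h(A_s|Q_t,A)\ge\epsilon w-3\lambda>0$, the variable $\psi_t$ is defined. By (11), $h(\psi_t|Q_s,\bar Y)\ge\lambda-\beta\lambda/10$.

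Apply (12) with $W=A_s$, using the path of the copy that contains $\phi$. We get $\alpha+\beta/10\ge3-4\beta/10$, a contradiction.

Outside an $O(\epsilon)$ fraction of $[t_1,t_2]$, a real scale $u$ has the required small increments on all of $[u-\lambda,u+\lambda]$. For such $u$, there are $s'<u<t$ such that, given $\bar Y$, each of $L_{s'}$ and $L'_{s'}$ determines every $\phi_t$. This proves (T2) for the new tree.

*Step 3: the new root is deficient.* Condition everything on $Y_0=\bar Y$. Put $L^1=L_{t_1}$ and $L^2=L'_{t_1}$. For $u\in[t_1,t_2]$, let $s(u)$ be the least real $s\ge t_1$ such that both $L_s$ and $L'_s$ determine $(\Phi^1_u,\Phi^2_u)$. Then $s(u)\le u$, and Step 2 supplies the bound $s_0$.

The first sentence of (D1) is now immediate. The second is trivial if $s(u)=t_1$. Otherwise one path, say $L'$, fails to determine $\Phi^1_u$ at every scale $s<s(u)$. By the interval rule, $(\Phi^1_u,L^2)$ determines $L'_s$ for all such $s$. So it determines $Z_u$.

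Suppose that $Z'$ determines $Z$ and $z$, that $L^1$ determines $z$, and that $(z,L^2)$ determines $Z'$. Then
$$h(Z'|Z)=h(z|Z)+h(Z'|z,Z)\ge h(Z'|Z,L^2)+h(Z'|Z,L^1).$$
With (D1), this shows that $F$ is nonnegative and nondecreasing. By Step 1, it also applies with $Z=Z_{t_2}$, $Z'=A_{t_2}$ and $z=\chi^A_{t_2}$. Using (13) and Lemma 16, we get
$$F(t_2)\le h(A_{t_2})-h(A_{t_2}|L^1)-h(A_{t_2}|L^2)\le(\alpha-2+O(\epsilon))w.$$

Hence $F'\le1-\beta/2$ on at least a $\beta/3$ fraction of $[t_1,t_2]$. The derivative of $h(Z_u)$ exceeds $K$ on at most a $4/K$ fraction. The derivatives of (13) exceed $\sqrt\epsilon$ on an $O(\sqrt\epsilon)$ fraction. So all requirements hold on a subset of $\mathcal T$ of positive measure. ∎

### 5.4 Completing the Proof

*Proof of Theorem 11.* Choose a rational $\gamma\ll\beta/K$. Take $M$ from Theorem 7 for $\gamma$ and $4K$. By Lemmas 18 and 19, there is a tree of depth $M$ and error $\epsilon\le\gamma$.

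Fix $t^*\in\mathcal T$ and scales $a<b'<t^*<b$ with $b-b'=\gamma(b-a)$. Take $b-a$ so small that the local statements in Definition 17 hold on $[a,b]$, and that its derivatives approximate the slopes over $[a,b]$ and $[b',b]$ to within $\epsilon$. In particular, $(L_a,Y)$ determines $\phi_b$ for every leaf $\phi$, and $s(b)<a$ at every internal vertex.

Let $\sigma$ be a fresh companion at scale $b$ that reads one leaf $\phi$. No leaf $\psi$ has $\psi_b$ determined by $(\sigma_{b'},Y)$. Otherwise (11) and (12), with $W=\sigma_{b'}$, would give $\alpha+2\epsilon\ge3(1-2\epsilon)$. By the interval rule, $(\sigma,Y,\psi_b)$ therefore determines $\sigma_{b'}$ for every leaf $\psi$.

Let $\hat\sigma$ consist of $\sigma_a$, $Y$, and the index of $\sigma_b$ among the segments inside $\sigma_{b'}$. Given $\hat\sigma$, the segment $\sigma_b$ and each $\psi_b$ determine one another. By (10),
$$h(\sigma_b|\hat\sigma)\ge(1-3\gamma)(b-a).$$
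Since $\hat\sigma$ determines $\psi_a$, we may assume that $\psi_b$ has range at most $N^{2K(b-a)}$ given $\hat\sigma$.

Evaluate every $\psi_b$ at the node of $\sigma$, and restrict in three ways.

1. Make all of the finitely many determinations just mentioned exact, along with those in (D1) at scale $b$.
2. At each internal vertex, make the differences between these values and the values at the nodes of $L^1,L^2$ constant. There are only $N^{o(1)}$ possibilities for these differences.
3. Make $\sigma_b$ uniform on exactly $2^T$ values given $\hat\sigma$, where $T=(h(\sigma_b|\hat\sigma)-o(1))\log N$.

Now $\hat\sigma$ specifies $2^T$ vectors $(\psi_b)_\psi$ that strictly increase in every coordinate. Append one more by adding $1$ to each coordinate of the last. Each coordinate increases by at most $2^{4KT}$ in total.

At every internal vertex, the tuple $(Z_b,(L^1,Y_0),(L^2,Y_0),\hat\sigma)$ is a frame, where $z_3$ is the position of $Q_{s(b)}$ in its slicing order. Indeed, $z_3$ is constant on the column because $s(b)<a$. Properties (F2) and (F3) follow from (D1) and the monotonicity of the leaves.

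Apply Theorem 7 at the vertex it provides, with $W=(Z_a,Y_0)$. The variable $\hat\sigma$ determines $W$. Dividing by $\log N$, we obtain
$$h(Z_b|W)\ge(1-\gamma)\big(h(Z_b|L^1,W)+h(Z_b|L^2,W)\big)+(1-O(\gamma))(b-a).$$
By (D2), each of the three exponents here is at most $2K(b-a)$. Therefore
$$F(b)-F(a)\ge(1-O(\gamma K))(b-a),$$
with an absolute implied constant. But (D2) also gives $F(b)-F(a)\le(1-\beta/2+\epsilon)(b-a)$. This contradiction proves that $\alpha\ge3$, and Theorems 5 and 2 follow. ∎
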